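\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ntr}{ntr}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
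\newcommand{\FF}{\mathbb{F}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{Counting algebraic tori and Artin representations by conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ordering Galois representations by their Artin conductor generalizes ordering number fields by their discriminant. The number of fields of degree $n$ and discriminant at most $X$ is known to be $O_n(X^{C(\log n)^2})$. However, for $n$-dimensional algebraic tori over $\QQ$, the best known exponent was $\exp(C(\log n)^2)$, due to Lee.

We close this gap: the number of $n$-dimensional tori of conductor at most $X$ is $O_n(X^{C(\log n)^2})$. We then show that the number of all $n$-dimensional complex Artin representations of conductor at most $X$ is $O_n(X^{n/2+o(n)})$. The latter bound is unconditional. For large $n$, it is roughly the square root of the expected number of cuspidal automorphic representations of $\GL_n$ in the same range.
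\end{abstract}

\maketitle

\section{Introduction}

\subsection{Counting number fields}
The number of fields of degree $n$ and absolute discriminant at most $X$ is conjectured to grow linearly in $X$. For general $n$, the known upper bounds have the form $O_n(X^\theta)$. Schmidt~\cite{Schmidt} obtained $\theta=(n+2)/4$. This was reduced to $\exp(C\sqrt{\log n})$ by Ellenberg and Venkatesh~\cite{EV}, to $C(\log n)^3$ by Couveignes~\cite{Couveignes}, and to $C(\log n)^2$ by Lemke Oliver and Thorne~\cite{LOT}. Smaller exponents are available for many particular Galois groups~\cite{LO1,LO2}.

The discriminant of a field is the Artin conductor of a permutation representation of $G_\QQ=\Gal(\overline\QQ/\QQ)$. The problem therefore has two natural extensions:
\begin{enumerate}[label=\textbf{(P\arabic*)}]
\item\label{P1} count the continuous representations $G_\QQ\to\GL_n(\ZZ)$, or equivalently the $n$-dimensional tori over $\QQ$, of conductor at most $X$;
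\item\label{P2} count the continuous representations $G_\QQ\to\GL_n(\CC)$ of conductor at most $X$.
\end{enumerate}

\subsection{Tori and Artin representations}
Lee~\cite{Lee1} conjectured that the answer to~\ref{P1} is asymptotic to $c_nX(\log X)^{n-1}$, and proved the upper bound $X^{1+o(1)}$ for $n=2,3$~\cite{Lee1,Lee2}. For general $n$, he recently proved the bound
\begin{equation}\label{eq:Lee}
O_n\bigl(X^{\exp(C(\log n)^2)}\bigr)
\end{equation}
and pointed out the large gap between this exponent and the one for number fields~\cite{Lee3}. This leaves open whether the bound of Lemke Oliver and Thorne holds for all tori, and even whether an exponent polynomial in $n$ is admissible.

In~\ref{P2}, infinitely many finite groups occur as images. The count is nevertheless finite by a theorem of Anderson, Blasius, Coleman, and Zettler~\cite{ABCZ}; see Rohrlich~\cite{Rohrlich} for questions about its growth. Their proof uses Jordan's theorem to pass to a field over which the representation becomes abelian, and the degree of this field can be as large as $(n+1)!$. Better bounds follow from conjectures. The strong Artin conjecture embeds the irreducible representations into the family of cuspidal automorphic representations of $\GL_n$. The number of those with analytic conductor at most $X$ is $O_{n,\varepsilon}(X^{2n+\varepsilon})$~\cite{BTZ}, and the Weyl--Schanuel law of Brumley and Mili\'cevi\'c~\cite{BM} predicts that it has order $X^{n+1}$. We know of no earlier unconditional bound for~\ref{P2} with an exponent polynomial in $n$.

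\subsection{Summary of the main results}
We prove the bounds
\[
O_n\bigl(X^{C(\log 2n)^2}\bigr)\ \text{ for~\ref{P1}},\qquad
O_n\bigl(X^{n/2+Cn^{1-c}}\bigr)\ \text{ for~\ref{P2}},
\]
where $c,C>0$ are absolute constants (Theorems~\ref{thm:tori} and~\ref{thm:artin}). The first replaces the exponent in~\eqref{eq:Lee} by its logarithm. Any further improvement in its order would also improve the bound for number fields. For large $n$, the second is smaller than the bound obtained by granting the strong Artin conjecture and counting all cusp forms. Lee's conjectured asymptotic formula remains open. Both proofs use the classification of finite simple groups.

\subsection{Outline of the approach}
An irreducible representation is induced from a primitive one, defined on the Galois group of a field of degree at most $n$. We count primitive representations in three steps.

\step{Remove the alternating groups.} A primitive rational representation is a tensor product of factors that come from number fields of small discriminant, and of one more factor (Section~\ref{sub:alt}). The image of the last factor has quasipolynomial order and has no elements close to $\pm1$ other than $\pm1$ (Section~\ref{sub:prim}).

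\step{Count the last factor.} Such a group has a full set of algebraically independent invariants of degree $O((\log 2n)^2)$ (Lemma~\ref{lem:invariants}). Their values at a short integral vector determine the representation up to bounded ambiguity (Lemma~\ref{lem:count}). This yields Theorem~\ref{thm:tori}.

\step{Separate the scalars.} A primitive complex representation has a projective image of bounded order. We count the projective representations using Theorem~\ref{thm:tori}, and recover the remaining abelian data by class field theory (Sections~\ref{sub:cft} and~\ref{sec:pf2}).

\medskip
Counting by the values of invariants goes back to~\cite{Schmidt,EV}, and the use of algebraically independent invariants follows~\cite{Couveignes,LOT,LO1}. For linear representations, the method was developed by Dummit~\cite{Dummit} and Lee~\cite{Lee3}, using the tuning modules of Wood and Yasuda~\cite{WY}. The degree of Lee's invariants is the size of an orbit, whereas ours is logarithmic in the order of the group. As in~\cite{Bhargava,LO1}, we exploit the fact that ramified primes must divide the conductor to a high power. Our bound for the order of a primitive group is a rational variant of results of Weisfeiler~\cite{Weisfeiler} and Collins~\cite{Collins}.

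\subsection{Structure of the paper}
We fix terminology in Section~\ref{sec:prelim} and state the theorems in Section~\ref{sec:main}. Section~\ref{sec:app} gives a consequence for Galois extensions. The lemmas are collected in Section~\ref{sec:ingr}, and the two theorems are proved in Sections~\ref{sec:pf1} and~\ref{sec:pf2}.

\section{Preliminaries}\label{sec:prelim}

The letters $c,C$ denote absolute positive constants, which may change from line to line. Implied constants depend only on the indicated subscripts, and $X,Y\geqslant2$. A number field $F$ is a subfield of $\overline\QQ\subset\CC$. It has absolute Galois group $G_F$, ring of integers $\mathcal O_F$, and absolute discriminant $D_F$. All homomorphisms from $G_F$ are continuous and have finite image.

\begin{definition}
Let $\tau\colon G_F\to\GL_m(\CC)$ be a representation with Artin exponents $a_\pp(\tau)$. Its \emph{conductor} is
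\[
\cond(\tau):=D_F^m\prod_\pp (N\pp)^{a_\pp(\tau)}.
\]
We call $\tau$ \emph{rational} if it can be realized over $\QQ$. The conductor of a torus over $\QQ$ is that of its character lattice.
\end{definition}

We use the following standard properties; see~\cite[Section~VII.11]{Neukirch}.
\begin{enumerate}[label=\textbf{(C\arabic*)}]
\item\label{C1} The conductor is multiplicative in direct sums, and $\cond(\Ind_{G_F}^{G_\QQ}\tau)=\cond(\tau)$. The permutation representation on $G_F/G_{F'}$ has conductor $D_{F'}$.
\item\label{C2} We have $a_\pp(\tau)\geqslant\rk(\tau(\sigma)-1)$ for every $\sigma$ in an inertia group at $\pp$. If $\pp$ does not divide $|\tau(G_F)|$, equality holds for some $\sigma$.
\item\label{C3} The contribution to $\cond(\tau)$ of the primes dividing $|\tau(G_F)|$ is bounded in terms of $[F:\QQ]$, $m$, and $|\tau(G_F)|$.
\end{enumerate}
The last property holds because a $p$-adic field has finitely many extensions of each degree.

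\begin{definition}
For a homomorphism $\varphi$ from $G_F$ to a finite group $\Gamma$, let $K_\varphi$ be the fixed field of its kernel, and let
\[
\Delta(\varphi):=D_F\prod_{\pp\text{ ramified in }K_\varphi/F}N\pp .
\]
\end{definition}

Given $\Gamma$ and a number field $K$, the number of pairs $(F,\varphi)$ with $K_\varphi\subset K$ is bounded in terms of $|\Gamma|$ and $[K:\QQ]$. We use this repeatedly to pass between homomorphisms and fields.

\begin{definition}
Let $k$ be $\QQ$ or $\CC$. A $k$-representation is \emph{primitive over $k$} if it is irreducible over $k$ and is not induced from a $k$-representation of a proper subgroup.
\end{definition}

\begin{example}\label{ex:fields}
If $[F:\QQ]=n$, the Weil restriction $\operatorname{Res}_{F/\QQ}\mathbb G_m$ is an $n$-dimensional torus of conductor $D_F$. It determines $F$ up to $O_n(1)$ choices.
\end{example}

\begin{example}
There are $\gg X^2$ primitive Dirichlet characters of conductor at most $X$, and their orders are unbounded. Thus the answers to~\ref{P1} and~\ref{P2} differ already for $n=1$.
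\end{example}

\section{Main results}\label{sec:main}

\begin{theorem}\label{thm:tori}
There is an absolute constant $C$ such that, for every $n\geqslant1$, the number of isomorphism classes of rational representations of $G_\QQ$ of dimension at most $n$ and conductor at most $X$ is
\[
O_n\bigl(X^{C(\log 2n)^2}\bigr).
\]
The same bound holds for the number of isomorphism classes of $n$-dimensional tori over $\QQ$ of conductor at most $X$.
\end{theorem}

\begin{theorem}\label{thm:artin}
There is an absolute constant $C$ such that, for every $n\geqslant1$, the number of isomorphism classes of complex representations of $G_\QQ$ of dimension at most $n$ and conductor at most $X$ is
\[
O_n\bigl(X^{n/2+Cn^{0.995}}\bigr).
\]
\end{theorem}

\begin{remark}
By Example~\ref{ex:fields}, Theorem~\ref{thm:tori} contains the bound of~\cite{LOT} up to the value of $C$. That bound is an input to our proof.
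\end{remark}

\begin{remark}
The term $n/2$ arises only in Case~\ref{case:e} of Section~\ref{sec:pf2}, from the trivial bound for class numbers. Suppose that no prime factor of $n$ exceeds $16n^{0.01}$. Then this case does not occur for irreducible representations of dimension exactly $n$, and the proof bounds their number by $O_n(X^{Cn^{0.98}})$.
\end{remark}

\section{Application to Galois extensions}\label{sec:app}

Theorem~\ref{thm:tori} bounds the number of extensions with a given Galois group in terms of their ramified primes, uniformly in the base field. We use this in the proof of Theorem~\ref{thm:artin}.

\begin{corollary}\label{cor:ext}
Let $\Gamma$ be a finite group with a faithful rational representation $\eta$ of dimension $d$. The number of pairs $(F,\varphi)$ with $[F:\QQ]=f$, $\varphi\colon G_F\to\Gamma$, and $\Delta(\varphi)\leqslant Y$ is
\[
O_{f,d}\bigl(Y^{Cd(\log 2fd)^2}\bigr).
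\]
\end{corollary}

\begin{proof}
The order of $\Gamma$ is $O_d(1)$ by Minkowski's theorem. By~\ref{C1}--\ref{C3}, the representation $\Ind_{G_F}^{G_\QQ}(\eta\circ\varphi)$ is rational of dimension $fd$ and conductor $O_{f,d}(Y^d)$. The fixed field of its kernel has degree $O_{f,d}(1)$ and contains $K_\varphi$. Now apply Theorem~\ref{thm:tori}.
\end{proof}

\section{Proof ingredients}\label{sec:ingr}

\begin{notation}
We use the following notation from now on.
\begin{itemize}[leftmargin=6mm]
\item $\Lambda:=(\log 2n)^2$. By~\cite[Theorem~1.1]{LOT} (and~\cite{Schmidt} in small degrees),
\begin{equation}\label{eq:LOT}
\#\{F: [F:\QQ]\leqslant n,\ D_F\leqslant X\}\ll_n X^{C\Lambda}.
\end{equation}
\item For $g\in\GL_m(\CC)$ of finite order, $\ntr g:=\tr(g)/m$ and $\nu(g):=\min_{\zeta\in\CC}\rk(g-\zeta)$. We write $\nu(g|V)$ and $\rk(g-1|V)$ to specify the representation.
\item $[g,h]:=ghg^{-1}h^{-1}$. The center of a group $H$ is $Z(H)$, and $C_H(\cdot)$ denotes a centralizer.
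\item A \emph{component} of a finite group is a subnormal quasisimple subgroup. See~\cite[Section~31]{Aschbacher} for the basic facts about components and the generalized Fitting subgroup.
\end{itemize}
\end{notation}

\subsection{Auxiliary lemmas}

\begin{lemma}\label{lem:matrix}
Let $g,h$ lie in a finite subgroup of $\GL_m(\CC)$, and let $g'\in\GL_{m'}(\CC)$ have finite order. Then
\begin{enumerate}
\item\label{m:rank} $\rk([g,h]-1)\leqslant2\nu(g)$;
\item\label{m:tensor} $\nu(g\otimes g')\geqslant m'\nu(g)$;
\item\label{m:gap} $\nu(g)\geqslant m(1-|\ntr g|)/2$;
\item\label{m:comm} $1-\operatorname{Re}\ntr[g,h]\leqslant4(1-|\ntr g|)$;
\item\label{m:length} the function $\ell(g):=(2-2|\ntr g|)^{1/2}$ satisfies $\ell(gh)\leqslant\ell(g)+\ell(h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For~\eqref{m:rank}, write $gh-hg=(g-\zeta)h-h(g-\zeta)$. For~\eqref{m:tensor}, diagonalize $g'$. For~\eqref{m:gap}, note that $|\tr g|\geqslant m-2\nu(g)$. Finally, choose an invariant Hermitian form and put $\|A\|^2:=\tr(AA^*)/m$. Then $\ell(g)=\min_{|\zeta|=1}\|g-\zeta\|$, which gives~\eqref{m:length}. The identity used for~\eqref{m:rank} gives $\|[g,h]-1\|\leqslant2\ell(g)$, which is~\eqref{m:comm}.
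\end{proof}

\begin{lemma}\label{lem:transfer}
Let $\tau$ be an $m$-dimensional representation of $G_F$ with image $H$, and let $\eta$ be a representation of $H$. Assume that $[F:\QQ]$, $\dim\eta$, and $|\eta(H)|$ are $O_n(1)$. If
\[
\dim\eta\leqslant\kappa m\quad\text{and}\quad\rk(\eta(g)-1)\leqslant\kappa\rk(g-1)\ \text{ for all }g\in H,
\]
then $\cond(\eta\circ\tau)\ll_n\cond(\tau)^\kappa$.
\end{lemma}

\begin{proof}
By~\ref{C2}, we have $a_\pp(\eta\circ\tau)\leqslant\kappa a_\pp(\tau)$ if $\pp$ does not divide $|\eta(H)|$. The other primes are covered by~\ref{C3}.
\end{proof}

\begin{lemma}\label{lem:reduction}
Let $k$ be $\QQ$ or $\CC$, and let $\theta\geqslant0$. Suppose that there are $O_n(X^\theta)$ pairs $(F,\tau)$ such that $\tau$ is a representation of $G_F$ that is primitive over $k$, $[F:\QQ]\dim\tau\leqslant n$, and $\cond(\tau)\leqslant X$. Then there are $O_n(X^{\theta+1})$ representations of $G_\QQ$ over $k$ of dimension at most $n$ and conductor at most $X$. Here representations are counted up to isomorphism.
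\end{lemma}

\begin{proof}
Every irreducible representation is induced from a primitive one, which has the same conductor by~\ref{C1}. A general representation is a sum of at most $n$ irreducible ones, and their conductors have product at most $X$. Splitting these conductors into dyadic ranges gives the bound $O_n(X^\theta(\log X)^n)$.
\end{proof}

\subsection{Bounds for simple groups}

Let $Q$ be a finite quasisimple group and $\theta$ a faithful irreducible character of $Q$. We say that $(Q,\theta)$ has \emph{Specht type} if $Q\cong A_a$ with $a\geqslant8$ and $\theta$ extends to $S_a$. In this case, $\theta$ is afforded by a Specht module $S^\lambda$, which is defined over $\QQ$. We refer to~\cite{JK} for the characters of $S_a$ and $A_a$.

\begin{lemma}\label{lem:simple}
There are absolute constants $\delta_0,C>0$ with the following property. If $(Q,\theta)$ does not have Specht type, $u:=\theta(1)$, and $S:=Q/Z(Q)$, then
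\[
|\theta(x)|\leqslant(1-\delta_0)u\ \text{ for all }x\in Q\setminus Z(Q),\qquad \log|S|\leqslant C(\log u)^2 .
\]
\end{lemma}

\begin{proof}
Since $|\theta(x)|<u$ for noncentral $x$, we may discard finitely many groups. Thus we may assume that $Q$ is of Lie type with a nonexceptional multiplier, or that $S=A_a$ with $a$ large.

In the first case, Gluck~\cite{Gluck} proved that $|\theta(x)|\leqslant\frac{19}{20}u$. If $S$ has rank $r$ over $\FF_q$, the Landazuri--Seitz bounds~\cite{LS}, \cite[Table~5.3.A]{KL} give $\log u\geqslant cr\log q$, whereas $\log|S|\leqslant Cr^2\log q$.

In the second case, let $y\in Q$ lie over a double transposition. We claim that
\begin{equation}\label{eq:altclaim}
|\theta(y)|\leqslant u/2\quad\text{and}\quad\log u\geqslant ca .
\end{equation}
Suppose first that $Q$ is the double cover of $A_a$. The preimage of the Klein group on four points is a quaternion group containing $Z(Q)$, so $\theta(y)=0$. Disjoint quadruples give $\lfloor a/4\rfloor$ pairwise commuting quaternion groups, so $u\geqslant2^{\lfloor a/4\rfloor}$.

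Otherwise, $Q=A_a$ and $\theta$ is one of the two constituents of the character $\chi$ of $S^\lambda$ for a self-conjugate $\lambda$. Then $\theta(y)/u=\chi(y)/\chi(1)$. Let $\mathcal K_2$, $\mathcal K_3$, and $\mathcal K_{22}$ be the sums of all transpositions, $3$-cycles, and double transpositions. Since $\chi$ vanishes on odd permutations, $\mathcal K_2$ acts as zero. The identity
\[
\mathcal K_2^2=\tbinom a2+3\mathcal K_3+2\mathcal K_{22}
\]
then gives $|\chi(y)|/\chi(1)=O(1/a)$, because $\mathcal K_3$ has $O(a^3)$ terms and $\mathcal K_{22}$ has $\gg a^4$ terms. Put $b:=\lambda_1$. All hook lengths are less than $2b$, so $\chi(1)\geqslant(a/(2eb))^a$. Also, $\lambda$ contains $(b,1^{b-1})$, so $\chi(1)\geqslant\binom{2b-2}{b-1}\geqslant2^{b-1}$. We use the first bound if $b\leqslant a/6$ and the second one otherwise. This proves~\eqref{eq:altclaim}.

The bound for $|S|$ follows from~\eqref{eq:altclaim}. Now let $x$ be noncentral. Its image in $A_a$ has a nontrivial commutator with some $3$-cycle. This commutator moves at most six points, so it lies in a natural copy of $A_6$. Since $A_6$ is simple, a double transposition is a product of at most $360$ conjugates of the commutator, hence of at most $720$ conjugates of the image of $x^{\pm1}$. Lemma~\ref{lem:matrix}\eqref{m:length} and~\eqref{eq:altclaim} give $1\leqslant\ell(y)\leqslant720\,\ell(x)$, as required.
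\end{proof}

\begin{lemma}\label{lem:aut}
Let $S$ be a nonabelian finite simple group that is not alternating of degree at least $8$. If $S$ has a nontrivial irreducible projective complex representation of degree $u$, then $\Aut(S)$ has a faithful rational representation of dimension at most $Cu^{1.97}$.
\end{lemma}

\begin{proof}
After discarding finitely many groups, $S$ is of Lie type over $\FF_q$. The table below gives $\alpha$ and $\beta$ such that $u\geqslant cq^\alpha$ (see~\cite[Table~5.3.A]{KL} and~\cite{Lubeck}) and $S$ has a proper parabolic subgroup of index at most $Cq^\beta$.
\[
\begin{array}{c|ccc}
S&\mathrm{PSL}_r&\PSp_{2r}\ (q\text{ even})&\mathrm{P}\Omega^{\epsilon}_r\ (r\geqslant7)\\\hline
\alpha&r-1&2r-1&r-3\\
\beta&r-1&2r-1&r-2
\end{array}
\]
\[
\begin{array}{c|cccccccccc}
S&{}^2B_2&{}^2G_2&G_2&{}^3D_4&{}^2F_4&F_4&E_6&{}^2E_6&E_7&E_8\\\hline
\alpha&3/2&2&3&5&11/2&8&11&11&17&29\\
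\beta&2&3&5&9&10&15&16&21&27&57
\end{array}
\]
These groups therefore have faithful permutation representations of degree at most $Cu^{57/29}$.

It remains to consider $\PSp_{2r}(q)$ with $q$ odd and $\mathrm{PSU}_r(q)$. These simple groups have an irreducible Weil character of degree $(q^r\pm1)/2$ and $(q^r+(-1)^rq)/(q+1)$, respectively, whose field of values has degree at most $2$. In both cases the degree is at most $Cu$; see~\cite{TZ}. By the Benard--Schacher theorem~\cite{BS}, a character of Schur index $s$ over $\QQ$ has a primitive $s$-th root of unity in its field of values. Hence $s\leqslant6$, and $S$ has a faithful rational representation of dimension at most $Cu$.

In all cases, we induce from $S$ to $\Aut(S)$. This multiplies the dimension by $|\operatorname{Out}(S)|\leqslant C\log|S|\leqslant C(\log u)^2$, and $57/29<1.97$.
\end{proof}

\subsection{Bounds for primitive groups}\label{sub:prim}

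In this subsection and the next, $H\subset\GL(V)$ is a finite group that is primitive over $k\in\{\QQ,\CC\}$, and $m:=\dim V$. We fix a maximal abelian normal subgroup $Z$ of $H$. Let $P$ be the Fitting subgroup of $C_H(Z)$, and let $E$ be the product of the components $Q_1,\dots,Q_s$ of $H$. The next lemma records standard facts.

\begin{lemma}\label{lem:structure}
\leavevmode
\begin{enumerate}
\item The group $Z$ is cyclic, and it consists of scalars if $k=\CC$. We have $Z(P)=C_H(PE)=Z$, and the Sylow subgroups of $P/Z$ are elementary abelian.
\item The irreducible complex constituents of $V$ restricted to $PE$ are Galois conjugate (equal, if $k=\CC$) to a tensor product $\theta_0\otimes\theta_1\otimes\dots\otimes\theta_s$ of faithful irreducible characters of $P,Q_1,\dots,Q_s$. The character $\theta_0$ vanishes outside $Z$, and $\theta_0(1)^2=|P/Z|$.
\end{enumerate}
\end{lemma}

\begin{proof}
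By Clifford's theorem, every normal subgroup of $H$ acts isotypically over $k$. This gives the assertions about $Z$. Every abelian normal subgroup of $H$ contained in $P$ commutes with $Z$, so it lies in $Z$ by maximality. In particular, $Z(P)=Z$.

If $P$ had nilpotency class $j\geqslant3$, the $(j-1)$-th term of its lower central series would be abelian and not central, which is impossible. So $P/Z$ is abelian. If its Sylow $p$-subgroup had exponent $p^j$ with $j\geqslant2$, the $p^{j-1}$-th powers of the $p$-elements of $P$ would generate an abelian normal subgroup not contained in $Z$, which is again impossible. The group $PE$ is the generalized Fitting subgroup of $C_H(Z)$, so its centralizer is $Z(P)=Z$.

Part~(2) follows because $PE$ is a central product acting isotypically. The last assertions hold for any faithful irreducible character of a group of class at most two.
\end{proof}

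We say that the component $Q_j$ has Specht type if $(Q_j,\theta_j)$ does.

\begin{lemma}\label{lem:componentgap}
If $g\in H$ does not centralize a component $Q$, and $Q$ does not have Specht type, then $|\ntr g|\leqslant1-\delta_0/16$.
\end{lemma}

\begin{proof}
If $g$ normalizes $Q$, it acts nontrivially on $Q/Z(Q)$, since $Q$ is perfect. Then $x:=[g,h]$ is a noncentral element of $Q$ for some $h\in Q$. Otherwise, $gQg^{-1}$ commutes with $Q$, and $x:=[[g,h],h']=[h^{-1},h']$ is a noncentral element of $Q$ for suitable $h,h'\in Q$. In both cases $|\ntr x|\leqslant1-\delta_0$ by Lemmas~\ref{lem:simple} and~\ref{lem:structure}. Apply Lemma~\ref{lem:matrix}\eqref{m:comm} once or twice.
\end{proof}

\begin{lemma}\label{lem:small}
There are absolute constants $C_0>0$ and $0<\delta<1$ with the following property. If $k=\QQ$ and $H$ has no component of Specht type, then
\begin{equation}\label{eq:small}
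\log|H|\leqslant C_0(\log2m)^2\quad\text{and}\quad|\ntr g|\leqslant1-\delta\ \text{ for all }g\in H\setminus\{\pm1\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi$ and $\mu$ be the functions of Euler and M\"obius. We have $\phi(|Z|)\leqslant m$, so $|Z|\leqslant2m^2$ and $|P|\leqslant2m^4$. Hence $|\Aut(P)|\leqslant|P|^{\log_2|P|}\leqslant\exp(C(\log2m)^2)$. Put $S_j:=Q_j/Z(Q_j)$. Since $\prod_{j\geqslant1}\theta_j(1)\leqslant m$, we have $s\leqslant\log_2m$, and Lemma~\ref{lem:simple} gives $\sum_j\log|S_j|\leqslant C(\log m)^2$. Simple groups are generated by two elements, so $|\Aut(E)|\leqslant s!\prod_j|S_j|^2$. The first inequality follows, because $H/Z$ embeds in $\Aut(P)\times\Aut(E)$.

If $x\in Z$ has order $o$, then all primitive $o$-th roots of unity occur equally often as its eigenvalues, so $\ntr x=\mu(o)/\phi(o)$. This proves the second inequality for $g\in Z$. Since $\ntr x=0$ for $x\in P\setminus Z$, it also shows that $\ntr x\leqslant1/2$ for all $x\in P\setminus\{1\}$. If $g$ does not centralize $P$, apply this to a nontrivial commutator $x=[g,h]$ with $h\in P$. Lemma~\ref{lem:matrix}\eqref{m:comm} gives $|\ntr g|\leqslant7/8$. Any remaining $g\notin Z$ does not centralize $E$, and Lemma~\ref{lem:componentgap} applies.
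\end{proof}

We call a finite subgroup of $\GL_m(\QQ)$ \emph{small} if it satisfies~\eqref{eq:small}.

\subsection{Alternating components}\label{sub:alt}

Suppose that $Q_1/Z(Q_1)\cong A_a$ with $a\geqslant8$. Let $Q_1,\dots,Q_t$ be the conjugates of $Q_1$ in $H$, and put $N:=Q_1\cdots Q_t$ and $u:=\theta_1(1)$. Conjugation defines a homomorphism
\[
\pi\colon H\to\Aut(A_a^t)=S_a\wr S_t
\]
with kernel $C_H(N)$. We view $\pi$ as a transitive permutation representation on $t$ blocks $\Omega_1,\dots,\Omega_t$ of $a$ points each.

\begin{lemma}\label{lem:perm}
For every $g\in H$, the permutation $\pi(g)$ moves at most $C(u^t/m)\,\nu(g)$ points. In particular, $\dim\pi=at\leqslant Cu^t$.
\end{lemma}

\begin{proof}
Suppose that $\pi(g)$ moves $b>0$ points. We may assume that it moves $b_1\geqslant b/t$ points of $\Omega_1$. For $h\in Q_1$, write $[g,h]=x_1\cdots x_t$ with $x_j\in Q_j$.

\step{Claim.} \emph{There is $h\in Q_1$ such that $\nu(x_1)\geqslant cb_1$ in every faithful irreducible representation of $Q_1$.}

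If $b_1<100$, it suffices to make $x_1$ noncentral, which is possible because $g$ does not centralize $Q_1$. Let $b_1\geqslant100$. There is a set $B\subset\Omega_1$ with $|B|\geqslant b_1/3$ and $\pi(g)B\cap B=\varnothing$: take alternate points on the cycles if $\pi(g)$ preserves $\Omega_1$, and $B=\Omega_1$ otherwise. Choose a prime $p$ with $|B|/2<p\leqslant|B|$, and let $h$ lie over a $p$-cycle supported in $B$.

The image of $x_1$ in $A_a$ is a $p$-cycle or a product of two disjoint $p$-cycles. It is conjugate in $A_a$ to its $j$-th power for every nonzero square $j$ modulo $p$. Since $|Z(Q_1)|\leqslant2$, the same holds for its unique lift of order $p$. This lift has a nontrivial eigenvalue, so it has at least $(p-1)/2$ distinct eigenvalues. It differs from $x_1$ by a scalar. Therefore $\nu(x_1)\geqslant(p-3)/2$, which proves the claim.

\smallskip
As a complex representation of $N$, the space $V$ is a sum of $m/u^t$ tensor products of $t$ representations of degree $u$. Lemma~\ref{lem:matrix}\eqref{m:rank},\eqref{m:tensor} and the inequality $t\leqslant u^{t-1}$ give
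\[
2\nu(g)\geqslant\rk([g,h]-1)\geqslant\frac m{u^t}\,u^{t-1}cb_1\geqslant c\,\frac m{u^t}\,b .
\]
For the last assertion, take $g\in N$ that moves all the points.
\end{proof}

\begin{lemma}\label{lem:factor}
Suppose that $k=\QQ$ and $Q_1$ has Specht type. Then $V\cong U\otimes W$ as rational representations of $H$, where $U$ is the pullback under $\pi$ of $(S^\lambda)^{\otimes t}$ for a partition $\lambda$ of $a$, and $W$ is primitive over $\QQ$. Moreover, $\dim U=u^t$ and
\[
\rk(g-1|W)\leqslant\rk(g-1|V)\quad\text{for all }g\in H.
\]
\end{lemma}

\begin{proof}
Here $N\cong A_a^t$. The constituent $\theta_1\otimes\dots\otimes\theta_t$ is realized over $\QQ$, so it is the only constituent of $V$ restricted to $N$, and it is $H$-invariant. Thus every $\theta_j$ is afforded by the same $S^\lambda$. The natural action of $S_a\wr S_t$ on $(S^\lambda)^{\otimes t}$ extends this constituent to a rational representation $U$ of $H$. Put $W:=\Hom_N(U,V)$. Evaluation is an isomorphism $U\otimes W\to V$. If $W$ were reducible or induced, the same would be true of $V$.

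The rank inequality is clear if $\pi(g)=1$. Otherwise, $g$ does not centralize $N$, which acts faithfully on $U$. So $g$ is not scalar on $U$, and $\nu(g|V)\geqslant\dim W$ by Lemma~\ref{lem:matrix}\eqref{m:tensor}.
\end{proof}

\subsection{Bound for small groups}

\begin{lemma}\label{lem:invariants}
Let $H\subset\GL_m(\QQ)$ be small. Then there are $H$-invariant polynomials $\Phi_1,\dots,\Phi_m\in\ZZ[x_1,\dots,x_m]$ of degree at most $C(\log2m)^2$ with nonzero Jacobian determinant.
\end{lemma}

\begin{proof}
If $m$ is bounded, so is $|H|$, and the lemma follows from Noether's degree bound. Let $m$ be large, and fix an invariant inner product on $\mathbb R^m$. For $g\in H$, the function $v\mapsto\langle gv,v\rangle$ on the unit sphere is $2$-Lipschitz and has mean $\ntr g$. By concentration of measure~\cite[Theorem~5.1.4]{Vershynin}, it deviates from its mean by more than $\delta/2$ on a set of measure at most $2\exp(-c\delta^2m)$. By~\eqref{eq:small} and the union bound, there is a unit vector $v$ such that
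\[
|\langle gv,v\rangle|\leqslant1-\delta/2\quad\text{for all }g\in H\setminus\{\pm1\}.
\]
Choose an even $d\leqslant C(\log2m)^2$ with $|H|\,d\,(1-\delta/2)^{d-2}<1$. For a unit vector $y$, consider the invariant
\[
\Psi_y(x):=\sum_{g\in H}\langle gx,y\rangle\langle gx,v\rangle^{d-1}.
\]
Its derivative at $v$ in the direction $y$ is
\[
\sum_{g\in H}\Bigl(\langle gy,y\rangle\langle gv,v\rangle^{d-1}+(d-1)\langle gv,y\rangle\langle gy,v\rangle\langle gv,v\rangle^{d-2}\Bigr).
\]
A term with $g=\pm1$ equals $1+(d-1)\langle v,y\rangle^2\geqslant1$. Every other term has absolute value at most $d(1-\delta/2)^{d-2}$. So the derivative is positive. Thus the differentials at $v$ of the invariants of degree $d$ have no common nonzero null vector. These invariants are spanned by those with integer coefficients, and we may choose $m$ of the latter whose differentials at $v$ are linearly independent.
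\end{proof}

\begin{lemma}\label{lem:count}
There are $O_n(X^{C\Lambda})$ pairs $(F,\eta)$ such that $\eta$ is a rational representation of $G_F$ with small image, taken up to isomorphism, $[F:\QQ]\dim\eta\leqslant n$, and $\cond(\eta)\leqslant X$.
\end{lemma}

\begin{proof}
Since $D_F\leqslant X$, we may fix $F$ by~\eqref{eq:LOT}. Put $f:=[F:\QQ]$ and $m:=\dim\eta$. Up to conjugacy, there are $O_n(1)$ choices for the image $H$, and we may assume that $H\subset\GL_m(\ZZ)$. We fix $H$ and the polynomials $\Phi_i$ from Lemma~\ref{lem:invariants}. Let $d\leqslant C\Lambda$ be a bound for their degrees. It suffices to count the fields $K:=K_\eta$.

By~\eqref{eq:small} and Lemma~\ref{lem:matrix}\eqref{m:gap}, we have $\rk(g-1)\geqslant\delta m/2$ for all $g\neq1$ in $H$. So~\ref{C2} gives $\Delta(\eta)\leqslant X^{2/(\delta m)}$. Applying~\ref{C1}--\ref{C3} to the regular representation of $H$, we obtain
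\[
D_K^{1/[K:\QQ]}\ll_n\Delta(\eta)^{1/f}\leqslant B:=X^{2/(\delta fm)}.
\]
By~\cite[Theorem~3.1]{BSTTTZ}, the ring $\mathcal O_K$ has a basis $(\omega_j)$ whose conjugates all have absolute value $O_n(D_K^{1/[K:\QQ]})=O_n(B)$. Let $e_1,\dots,e_m$ be the standard basis of $\ZZ^m$, and put
\[
\xi_{ij}:=\sum_{\sigma\in\Gal(K/F)}\sigma(\omega_j)\,\eta(\sigma)e_i\in\mathcal O_K^m .
\]
Every integer linear combination $\xi$ of these vectors satisfies
\begin{equation}\label{eq:tuning}
\sigma(\xi)=\eta(\sigma)^{-1}\xi\quad\text{for all }\sigma\in\Gal(K/F).
\end{equation}
The $\xi_{ij}$ span $\CC^m$, because the embeddings $\sigma$ are linearly independent over $\CC$.

Multiply the Jacobian determinant of $(\Phi_i)$ by a nonzero coordinate of $(g-1)x$ for each $g\in H\setminus\{1\}$. The result is a nonzero polynomial of degree $O_n(1)$. Hence it does not vanish at some integer combination $\xi$ of the $\xi_{ij}$ with coefficients $O_n(1)$. This $\xi$ has trivial stabilizer in $H$, so $K=F(\xi)$ by~\eqref{eq:tuning}.

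By~\eqref{eq:tuning}, the numbers $b_i:=\Phi_i(\xi)$ lie in $\mathcal O_F$. Their conjugates have absolute value $O_n(B^d)$. The difference of two distinct elements of $\mathcal O_F$ has a conjugate of absolute value at least $1$, so a packing argument leaves $O_n(B^{df})$ choices for each $b_i$. Thus there are $O_n(B^{dfm})=O_n(X^{2d/\delta})$ choices for $(b_1,\dots,b_m)$. Finally, $\xi$ is a nonsingular solution of the system $\Phi_i(x)=b_i$, and B\'ezout's theorem allows at most $d^m$ such solutions.
\end{proof}

\subsection{Bounds from class field theory}\label{sub:cft}

The first lemma is a quantitative form of the usual method for lifting projective Galois representations; compare Tate's theorem in~\cite[Section~6]{Serre}. The other two count solutions of embedding problems by twisting, as in~\cite{KM,LO2}.

\begin{lemma}\label{lem:lift}
Let $p$ be a prime, and let $\widetilde\Gamma\to\Gamma$ be a central extension of finite groups with cyclic kernel of order $z=8p$. Let $\varphi\colon G_F\to\Gamma$ and $f:=[F:\QQ]$. Then there are a field $F'\supset F$ of degree $f'\leqslant f^3z^4$ over $\QQ$ and a lift $\widetilde\varphi\colon G_{F'}\to\widetilde\Gamma$ of the restriction of $\varphi$ such that
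\[
\Delta(\widetilde\varphi)\ll_{f,z}\Delta(\varphi)^{3f'}.
\]
\end{lemma}

\begin{proof}
Let $R$ be the product of the rational primes dividing $z\Delta(\varphi)$. Put $F_1:=F(\mu_z)$ and $f_1:=[F_1:\QQ]\leqslant fz$. Let $e$ be the product, over the primes $l\mid z$, of the largest power of $l$ not exceeding $f_1$. Then $e\leqslant f_1^2$. We set $F':=F_1(R^{1/(ze)})$, so $f'\leqslant f^3z^4$. The field $F'$ is unramified over $\QQ$ outside $R$, whence $D_{F'}\ll_{f,z}R^{f'}$.

At a prime dividing $R$, the ramification index of $F'/\QQ$ is divisible by $ze$, and that of $F_1/\QQ$ is at most $f_1$. By the choice of $e$, the ramification index of $F'/F_1$ is divisible by $z$.

Identify the kernel of $\widetilde\Gamma\to\Gamma$ with $\mu_z$. The obstruction to lifting $\varphi$ over $F_1$ lies in $H^2(G_{F_1},\mu_z)=\operatorname{Br}(F_1)[z]$. It vanishes at the infinite places, which are complex, and at the primes not dividing $R$, where $\varphi$ is unramified. At the remaining primes, it is killed by passing to $F'$. By the Albert--Brauer--Hasse--Noether theorem, there is a lift $\widetilde\varphi_0$ over $F'$.

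For a prime $\pp\nmid R$ of $F'$, the restriction of $\widetilde\varphi_0$ to inertia takes values in $\mu_z$. It is therefore the $b_\pp$-th power of the Kummer character of a uniformizer, where we may take $b_\pp=0$ for almost all $\pp$. By Minkowski's bound, there is $\alpha\in F'$ with $(\alpha)=\mathfrak b\prod_{\pp\nmid R}\pp^{-b_\pp}$, where $\mathfrak b$ is integral and $N\mathfrak b\leqslant D_{F'}^{1/2}$. Let $\widetilde\varphi$ be the product of $\widetilde\varphi_0$ and the $\mu_z$-valued Kummer character of $\alpha$. It is unramified outside $R\mathfrak b$. Hence $\Delta(\widetilde\varphi)\leqslant D_{F'}^{3/2}R^{f'}\ll_{f,z}R^{3f'}$, and $R\leqslant z\Delta(\varphi)$.
\end{proof}

\begin{lemma}\label{lem:cocycle}
Let $[F:\QQ]\leqslant n$, let $p$ be a prime dividing a positive integer $R$, and let $G_{F,R}$ be the Galois group of the maximal extension of $F$ unramified outside $R\infty$. Let $M$ be an $\FF_p[G_{F,R}]$-module with $1<|M|=O_n(1)$, and let $\pi_M$ be the permutation representation on the set $\Hom(M,\FF_p)$. Then the number of cocycles satisfies
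\[
|Z^1(G_{F,R},M)|\ll_nR\,\cond(\pi_M)^{1/2+1/n}.
\]
\end{lemma}

\begin{proof}
Evaluation embeds $M$ in the module $I$ of all functions $\Hom(M,\FF_p)\to\FF_p$. Since $|I|=O_n(1)$, the long exact sequence gives $|Z^1(G_{F,R},M)|\ll_n|H^1(G_{F,R},I)|$. Let $L_j$ be the fields corresponding to the orbits on $\Hom(M,\FF_p)$, so that $\prod_jD_{L_j}=\cond(\pi_M)$. By Shapiro's lemma,
\[
H^1(G_{F,R},I)=\prod_j\Hom(G_{L_j,R},\FF_p).
\]
By class field theory, the order of the $j$-th factor is at most the class number of $L_j$ times a factor $O_n(1)$ for each place above $R\infty$. The class number is $O_n(D_{L_j}^{1/2+1/n})$. The product of all the local factors is $O_n(R)$ by the divisor bound.
\end{proof}

\begin{lemma}\label{lem:twist}
Let $[F:\QQ]\leqslant n$ and $\cond(\tau)\leqslant X$. There are $O_n(X^6)$ characters $\chi$ of $G_F$ with $\cond(\tau\otimes\chi)\leqslant X$.
\end{lemma}

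\begin{proof}
The Artin exponent is the integral, over the upper numbering, of the codimension of the invariants of the ramification groups. If $\chi$ is nontrivial on such a group, so is $\tau$ or $\tau\otimes\chi$. Hence $a_\pp(\chi)\leqslant a_\pp(\tau)+a_\pp(\tau\otimes\chi)$, and the conductor ideal $\mathfrak q$ of $\chi$ has norm at most $X^2$. There are $O_n(X^3)$ such ideals. For each of them, the narrow ray class group has order $O_n(D_FN\mathfrak q)=O_n(X^3)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:tori}}\label{sec:pf1}

\begin{proof}
By Lemma~\ref{lem:reduction}, it suffices to count pairs $(F,\tau)$ such that $\tau$ is primitive over $\QQ$ of dimension $m$, $[F:\QQ]m\leqslant n$, and $\cond(\tau)\leqslant X$. Let $H\subset\GL(V)$ be the image of $\tau$.

We apply Lemma~\ref{lem:factor} to $V$, then to the image of $H$ on the second factor, and so on, as long as there is a component of Specht type. The dimension drops at each step, so we arrive at
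\[
V\cong U_1\otimes\dots\otimes U_r\otimes W .
\]
Each $U_j$ has dimension at least $2$ and is obtained from a transitive permutation representation $\pi_j$ of $H$ and a partition. The image of $H$ on $W$ is small by Lemma~\ref{lem:small}. There are $O_n(1)$ choices for $m$, $r$, the wreath products, and the partitions, and we fix them. Then $\tau$ is determined by the homomorphisms $\pi_j\circ\tau$ and by the representation $\eta$ of $G_F$ on $W$.

\step{Claim~1: there are $O_n(X^{C\Lambda\dim U_j/m})$ pairs $(F,\pi_j\circ\tau)$.}
Put $V_j:=U_j\otimes\dots\otimes U_r\otimes W$. Lemmas~\ref{lem:perm} and~\ref{lem:matrix}\eqref{m:tensor} give $\dim\pi_j\leqslant C\dim U_j$ and
\[
\rk(\pi_j(g)-1)\leqslant C\,\frac{\dim U_j}{\dim V_j}\,\nu(g|V_j)\leqslant C\,\frac{\dim U_j}{m}\,\nu(g|V).
\]
Let $F_j\supset F$ be the field corresponding to a point stabilizer. It has degree at most $Cn$ over $\QQ$. By~\ref{C1} and Lemma~\ref{lem:transfer},
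\[
D_{F_j}=\cond(\pi_j\circ\tau)\ll_nX^{C\dim U_j/m}.
\]
The normal closure of $F_j$ contains $K_{\pi_j\circ\tau}$, so the claim follows from~\eqref{eq:LOT}.

\step{Claim~2: there are $O_n(X^{C\Lambda})$ pairs $(F,\eta)$.}
Iterating the inequality in Lemma~\ref{lem:factor}, we get $\rk(g-1|W)\leqslant\rk(g-1|V)$. Lemma~\ref{lem:transfer} with $\kappa=1$ gives $\cond(\eta)\ll_nX$, and Lemma~\ref{lem:count} applies.

\medskip
Since $\sum_j\dim U_j\leqslant\prod_j\dim U_j\leqslant m$, the product of all these bounds is $O_n(X^{C\Lambda})$. This proves the statement about representations.

The rational representation attached to a torus determines its splitting field. The group $\GL_n(\ZZ)$ has finitely many conjugacy classes of finite subgroups, so only $O_n(1)$ tori of dimension $n$ have the same splitting field. The statement about tori follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:artin}}\label{sec:pf2}

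\begin{proof}
By Lemma~\ref{lem:reduction}, it suffices to count pairs $(F,\tau)$ such that $\tau$ is primitive over $\CC$ of dimension $m$, $fm\leqslant n$ for $f:=[F:\QQ]$, and $\cond(\tau)\leqslant X$. Let $H\subset\GL(V)$ be the image of $\tau$, and keep the notation of Section~\ref{sub:prim}. The group $Z$ contains every abelian normal subgroup of $H$, so $|H/Z|=O_n(1)$ by Jordan's theorem.

Let $N_1,\dots,N_h$ be the following normal subgroups of $H$: the products of the conjugacy classes of components, and the nonabelian Sylow subgroups of $P$. Together with $Z$, they generate $PE$. By Lemma~\ref{lem:structure}, $N_i$ acts on $V$ by a multiple of an irreducible representation $V_i$. Its dimension $m_i$ is at least $2$, and $\prod_im_i$ divides $m$. In particular,
\begin{equation}\label{eq:sum}
h\leqslant\log_2n\quad\text{and}\quad\sum_im_i^2\leqslant m^2 .
\end{equation}
Write $V=V_i\otimes V_i'$, with $N_i$ acting on the first factor. Every $g\in H$ normalizes $\End(V_i)\otimes1$, so it has the form $g_i\otimes g_i'$ with factors of finite order. The map $g\mapsto g_i$ identifies $\Gamma_i:=H/C_H(N_i)$ with a subgroup of $\PGL(V_i)$. By Lemma~\ref{lem:matrix}\eqref{m:tensor},
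\begin{equation}\label{eq:nu}
\nu(g)\geqslant(m/m_i)\,\nu(g_i).
\end{equation}

Let $\varphi_i\colon G_F\to\Gamma_i$ be the resulting homomorphism. Since $C_H(PE)=Z$, the compositum of $F$ and the $K_{\varphi_i}$ is the fixed field of the kernel of the projectivization of $\tau$. A finite group has finitely many projective representations of each dimension. So $F$ and the $K_{\varphi_i}$ determine the projectivization up to $O_n(1)$ choices, and then Lemma~\ref{lem:twist} leaves $O_n(X^6)$ choices for $\tau$.

We fix $f$, $m$, the $m_i$, and the isomorphism types of the groups $N_i/Z(N_i)$; there are $O_n(1)$ possibilities. For each $i$, we will bound the number of pairs $(F,K_{\varphi_i})$ by $O_n(X^{\vartheta_i})$. There are five cases.
\begin{enumerate}[label=(\alph*)]
\item\label{case:a} $N_i/Z(N_i)\cong A_a^t$ with $a\geqslant8$.
\item\label{case:b} $N_i/Z(N_i)\cong S^t$ for another nonabelian simple group $S$.
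\item\label{case:c} $N_i$ is a $p$-group, $p\leqslant16n^{0.01}$, and $f\geqslant n^{0.1}$.
\item\label{case:d} $N_i$ is a $p$-group, $p\leqslant16n^{0.01}$, and $f<n^{0.1}$.
\item\label{case:e} $N_i$ is a $p$-group and $p>16n^{0.01}$.
\end{enumerate}

\step{Case~\ref{case:a}.}
By Lemmas~\ref{lem:perm} and~\ref{lem:transfer}, the field $K_{\varphi_i}$ lies in the normal closure of a field of degree at most $Cn$ and discriminant $O_n(X^C)$. By~\eqref{eq:LOT}, we can take $\vartheta_i=C\Lambda$.

\step{Case~\ref{case:b}.}
If $g\in H$ has nontrivial image in $\Gamma_i$, then $\nu(g)\geqslant cm$ by Lemmas~\ref{lem:componentgap} and~\ref{lem:matrix}\eqref{m:gap}. By~\ref{C2}, this implies
\begin{equation}\label{eq:Delta}
\Delta(\varphi_i)\leqslant X^{C/m}.
\end{equation}
We have $m_i=u^t$, where $u$ is the degree of a nontrivial irreducible projective representation of $S$. The group $\Gamma_i$ embeds in $\Aut(S)\wr S_t$. By Lemma~\ref{lem:aut}, the latter has a faithful rational representation of dimension $d\leqslant Ctu^{1.97}\leqslant Cm^{1.97}$. Corollary~\ref{cor:ext} and~\eqref{eq:Delta} give the exponent $C\Lambda d/m$, so we can take $\vartheta_i=C\Lambda n^{0.97}$.

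\step{Preparation for Cases~\ref{case:c}--\ref{case:e}.}
The image $M$ of $N_i$ in $\PGL(V_i)$ is elementary abelian of order $m_i^2=p^{2r}$, and commutators define a symplectic form on it. Up to conjugacy, $M$ is the image of the Heisenberg group. Hence $\Gamma_i$ lies in its normalizer, the projective Clifford group $\mathcal C$, which is an extension
\[
1\to M\to\mathcal C\to\Sp_{2r}(p)\to1 .
\]
The group $\mathcal C$ is the image of a finite subgroup $\widetilde{\mathcal C}\subset\GL_{m_i}(\QQ(\mu_{8p}))$; see~\cite[Sections~6 and~7]{NRS}. After adjoining $\mu_{8p}$, we may assume that the kernel of $\widetilde{\mathcal C}\to\mathcal C$ is $\mu_{8p}$.

Let $\gamma\in\GL(V_i)$ have finite order and lie over a nontrivial element of $\mathcal C$. Then
\begin{equation}\label{eq:clifford}
|\ntr\gamma|\leqslant p^{-1/2}.
\end{equation}
Indeed, $\tr\gamma=0$ if $\gamma$ lies over $M$. Otherwise, observe that $|\tr\gamma|^2$ is the trace of conjugation by $\gamma$ on $\End(V_i)$. This space is the direct sum of $p^{2r}$ lines indexed by $M$. Conjugation permutes these lines and fixes at most $p^{2r-1}$ of them, which proves~\eqref{eq:clifford}.

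By~\eqref{eq:nu}, \eqref{eq:clifford}, and Lemma~\ref{lem:matrix}\eqref{m:gap}, we have $\nu(g)\geqslant m/8$ whenever $g$ has nontrivial image in $\Gamma_i$. So~\eqref{eq:Delta} holds in these cases as well. We regard $\varphi_i$ as a homomorphism to $\mathcal C$.

\step{Case~\ref{case:c}.}
There are exactly $pm_i^2$ matrices $x$ that lie over $M$ and satisfy $x^p=1$. They span $\End(V_i)$, so $\mathcal C$ permutes them faithfully by conjugation. Corollary~\ref{cor:ext} and~\eqref{eq:Delta} give the exponent $C\Lambda pm_i^2/m\leqslant C\Lambda pn/f$. We can take $\vartheta_i=C\Lambda n^{0.91}$.

\step{Case~\ref{case:d}.}
Apply Lemma~\ref{lem:lift} to $\widetilde{\mathcal C}\to\mathcal C$, with $z=8p$. We obtain a field $F'$ of degree $f'\leqslant f^3z^4$ and a homomorphism $\widetilde\varphi\colon G_{F'}\to\widetilde{\mathcal C}$ such that $K_{\widetilde\varphi}\supset K_{\varphi_i}$ and $\Delta(\widetilde\varphi)\ll_nX^{Cf'/m}$. By restriction of scalars, $\widetilde{\mathcal C}$ has a faithful rational representation of dimension at most $zm_i$. Corollary~\ref{cor:ext} gives the exponent $C\Lambda f'z\leqslant C\Lambda f^3z^5$. We can take $\vartheta_i=C\Lambda n^{0.35}$.

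\step{Case~\ref{case:e}.}
Let $\psi\colon G_F\to\Sp_{2r}(p)$ and $\overline\psi\colon G_F\to\PSp_{2r}(p)$ be induced by $\varphi_i$. The group $\PSp_{2r}(p)$ acts faithfully on the lines of $M$, and there are at most $2m_i^2/p$ lines. By Corollary~\ref{cor:ext} and~\eqref{eq:Delta}, the number of pairs $(F,\overline\psi)$ is $O_n(X^{C\Lambda n^{0.99}})$.

Next, fix $R:=2p\Delta(\varphi_i)$. There are $O_n(X^C)$ choices, and $\varphi_i$ factors through $G_{F,R}$. Two lifts of $\overline\psi$ to $\Sp_{2r}(p)$ differ by a quadratic character of $G_{F,R}$. Lemma~\ref{lem:cocycle}, applied to the trivial module $\FF_2$, leaves $O_n(X^C)$ choices for $\psi$.

Now fix a $\psi$ that arises from one of our representations $\tau$. It makes $M$ a $G_{F,R}$-module, and two lifts of $\psi$ to $\mathcal C$ differ by a cocycle with values in $M$. To apply Lemma~\ref{lem:cocycle}, we estimate $\cond(\pi_M)$.

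Let $g\in H$ have order $o\geqslant2$ in $\Gamma_i$. Its cycles on $\Hom(M,\FF_p)$ have length at most $o$, so
\[
\rk(\pi_M(g)-1)\leqslant m_i^2(1-1/o).
\]
Rescale $g_i$ so that $g_i^o=1$. By~\eqref{eq:clifford}, the multiplicity of any eigenvalue $\zeta$ of $g_i$ is
\[
\frac1o\sum_{j=0}^{o-1}\zeta^{-j}\tr(g_i^j)\leqslant m_i\bigl(1/o+p^{-1/2}\bigr).
\]
Together with~\eqref{eq:nu}, this gives
\[
\nu(g)\geqslant m\bigl(1-1/o-p^{-1/2}\bigr)\geqslant m(1-1/o)\bigl(1-2p^{-1/2}\bigr).
\]
Lemma~\ref{lem:transfer} therefore yields $\cond(\pi_M)\ll_nX^\kappa$, where
\[
\kappa:=\frac{m_i^2}{m\,(1-2p^{-1/2})}\leqslant\frac{m_i^2}{m}\bigl(1+n^{-0.005}\bigr)\leqslant2n .
\]
By Lemma~\ref{lem:cocycle}, there are $O_n(X^{\kappa/2+C})$ choices for $\varphi_i$. Altogether, we can take
\[
\vartheta_i=\frac{m_i^2}{2m}\bigl(1+n^{-0.005}\bigr)+C\Lambda n^{0.99}.
\]

\medskip
We now multiply the bounds for all $i$, the bound~\eqref{eq:LOT} for $F$, and the bound for the number of twists. By~\eqref{eq:sum}, the total exponent is at most
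\[
\frac m2\bigl(1+n^{-0.005}\bigr)+C\Lambda n^{0.99}\log2n\leqslant\frac n2+Cn^{0.995}.\qedhere
\]
\end{proof}

\end{document}
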